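\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\chr}{char}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Kb}{\overline K}
\renewcommand{\emptyset}{\varnothing}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\varepsilon}

\begin{document}

\title[The Kaplansky-Lvov conjecture in linear size]{The Kaplansky-Lvov multilinear conjecture for matrices of size linear in the degree}
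\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
According to the Kaplansky-Lvov conjecture, a multilinear noncommutative polynomial maps tuples of $d\times d$ matrices onto a vector space. We prove this for complex polynomials of any degree $n$ as soon as $d\ge Cn$, where $C$ is an absolute constant. The image of a nonzero polynomial then consists of all traceless matrices or of all matrices, and for this conclusion a linear bound is best possible. We also prove the conjecture for every $d$ when the polynomial does not vanish identically on upper triangular $2\times2$ matrices.
\end{abstract}

\maketitle

\section{Introduction and the Statement of the Main Result}

The theory of polynomial identities \cite{Row80} studies the noncommutative polynomials that vanish on a matrix algebra. Much less is known about the values taken by all the others. The best known question about them is the following (see \cite[Question 1.98]{Dn93} and the survey \cite{KMRY20}).

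\begin{conj}[The Kaplansky-Lvov multilinear conjecture]\label{conj:kap}
For every multilinear polynomial $f$ over a field $K$ and every $d\in\N$, the image of $f$ in $M_d(K)$ is a vector space.
\end{conj}

The case $K=\C$ has received the most attention, and we describe earlier work in this setting. The span of the image is $\{0\}$, the scalars, the space $\fsl_d(\C)$ of traceless matrices, or $M_d(\C)$ \cite{BK09}. That $xy-yx$ has image $\fsl_d(\C)$ is classical \cite{Sho37,AM57}. Kanel-Belov, Malev and Rowen settled the case $d=2$ \cite{KMR12} and obtained partial results for $d=3$ \cite{KMR16}. Mesyan \cite{Mes13} conjectured that a nonzero multilinear polynomial of degree $n$ attains every traceless matrix when $d\ge n-1$, and proved this for $n=3$. For $n=4$ see \cite{BW13,FMS22}; in \cite{FMS22} his conjecture is extended to the range $d>n/2$.

Dykema and Klep \cite{DK16} proved Conjecture \ref{conj:kap} in degree three when $d$ is even or $d<17$, and Vitas \cite{Vit26a} removed the restriction on $d$. Recently Vitas \cite{Vit26b} proved the conjecture in each degree $n$ for all $d$ beyond a bound $N_n$. The bound obtained there exceeds $2^{2^{n!}}$.

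Our main result replaces it by a bound linear in $n$. It also covers all sizes $d$ for a large class of polynomials of arbitrary degree.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every infinite field $K$ and every nonzero multilinear polynomial $f$ of degree $n$ over $K$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item\label{it:thm1} Let $d\ge Cn$. If $f$ is not a sum of commutators, then its image in $M_d(K)$ is $M_d(K)$. If $f$ is a sum of commutators, and either $\chr K\nmid d$ or $K$ is algebraically closed, then its image is $\fsl_d(K)$.
\item\label{it:thm2} Suppose that $K$ is algebraically closed and that $f$ is not a polynomial identity of the upper triangular $2\times2$ matrices. Then the image of $f$ in $M_d(K)$ is a vector space for every $d\in\N$.
\end{enumerate}
\end{thm}

The order of the bound in \ref{it:thm1} is optimal: by the Amitsur-Levitzki theorem, the standard polynomial of degree $n$ vanishes on $M_d(K)$ whenever $d\le n/2$. The hypothesis on $f$ in \ref{it:thm2} is automatic for $n\le3$, as one sees by substituting $e_{11},e_{12},e_{22}$ for the letters of a word of $f$. Thus Theorem \ref{thm:main} contains the results of \cite{DK16,Vit26a,Vit26b} just quoted. It does not settle Conjecture \ref{conj:kap} in full, nor in the whole range $d>n/2$. The proof gives \ref{it:thm1} for $d\ge\max(200n,d_0)$, where $d_0$ is an absolute constant from the three primes theorem which we have not computed.

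We use the one-wiggle families of clock-and-shift matrices from \cite{DK16}, and the reduction to diagonal matrices of special sizes from \cite{Vit26b}. The new ingredient is a construction that produces the required diagonal matrices in size $sp$, for a bounded $s$ and \emph{every} prime $p\ge2n$ other than $\chr K$. We arrange $s$ independently scaled blocks of size $p$ in a cycle, and twist the cycle by a clock-and-shift matrix. The resulting linear problem splits into $p$ small systems. Each of them rules out at most one line in the plane $\F_p^2$ of twists, and these lines cannot cover the plane.

\subsection{Reader's guide}
Section \ref{sec:prelim} contains notation and some linear algebra. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Subsection \ref{subsec:wiggle} explains the reduction to diagonal matrices, and Subsection \ref{subsec:prime} contains the main construction. Part \ref{it:thm1} is deduced in Subsection \ref{subsec:large}, and part \ref{it:thm2} is proved independently in Subsection \ref{subsec:all}. A lemma on similarity is proved in Appendix \ref{app:proof}.

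\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is an infinite field with algebraic closure $\Kb$. Thus finitely many nonzero commutative polynomials over $K$ can be made simultaneously nonzero at a point with coordinates in $K$. We write $e_{ij}$ for the matrix units and $\cD_d$ for the diagonal $d\times d$ matrices.

\subsection{Words and polynomials}
A \textbf{multilinear} polynomial of degree $n$ is a linear combination $f$ of words in $n$ noncommuting letters, each word containing every letter exactly once. Its set of values on $M_d(K)$ is denoted by $\Image f$. This set is stable under similarity and under multiplication by scalars.

\begin{remark}\label{rem:cyc}
The \textbf{cyclic class} of a word is the set of its cyclic rotations. The commutators $PQ-QP$ in the free algebra span the same space as the differences of words from a common cyclic class. Hence $f$ is a sum of commutators exactly when its coefficients add up to zero on each cyclic class. In that case $\Image f\subseteq\fsl_d(K)$.
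\end{remark}

\subsection{Clock-and-shift matrices}
Index rows and columns by $\Z/d\Z$ and let $v=\sum_je_{j,j+1}$ be the \textbf{shift}. The decomposition $M_d(K)=\bigoplus_j\cD_dv^j$ is a grading of the algebra by $\Z/d\Z$. If $\omega\in\Kb$ is a primitive $d$-th root of unity, the \textbf{clock} is $u=\diag(1,\omega,\ldots,\omega^{d-1})$. Its powers form a basis of the diagonal matrices over $\Kb$, and
\begin{equation}\label{eq:keyRel}
v^bu^a=\omega^{ab}u^av^b\qquad(a,b\in\Z).
\end{equation}

In characteristic zero the next lemma is immediate on substituting the basis $u^av^b$ into $f$. We include a proof that works in all characteristics.

\begin{lemma}\label{lem:scalar}
Let $K$ be algebraically closed and let $f$ be multilinear. If $I_d$ lies in the span of $\Image f$, then $I_d\in\Image f$.
\end{lemma}

\begin{proof}
Let $\tau$ be conjugation by $v$, and let $V_{j,\lambda}$ be the generalized $\lambda$-eigenspace of $\tau$ in $\cD_dv^j$. As $\tau$ is an algebra automorphism, these spaces form a grading of $M_d(K)$ by $\Z/d\Z\times K^\times$. Since $I_d\in V_{0,1}$, there are $A_i\in V_{j_i,\lambda_i}$ with $\sum j_i=0$, $\prod\lambda_i=1$ and $f(A_1,\ldots,A_n)\ne0$.

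Put $B_i=(\tau-\lambda_i)^{r_i}A_i$, where the $r_i\ge0$ have the largest possible sum subject to $B=f(B_1,\ldots,B_n)\ne0$. Expanding $\tau B_i=\lambda_iB_i+(\tau-\lambda_i)B_i$ and using maximality, we get $\tau B=f(\tau B_1,\ldots,\tau B_n)=B$. So $B$ is a nonzero diagonal matrix commuting with $v$, that is, a nonzero scalar.
\end{proof}

\subsection{Similarity}
We need Fillmore's theorem, which is valid over any field.

\begin{prop}[Fillmore \cite{Fil69}; see also \cite{Bor17}]\label{prop:fill}
If $A\in M_d(K)$ is not scalar and $\de_1,\ldots,\de_d\in K$ have sum $\Tr A$, then $A$ is similar to a matrix with diagonal $(\de_1,\ldots,\de_d)$.
\end{prop}

The following is a variant, for infinite fields, of \cite[Proposition 2.2]{Vit26b}. It is proved in Appendix \ref{app:proof}.

\begin{lemma}\label{lem:blocks}
Let $d=d_1+\cdots+d_r$, where $r\ge5$ and $2\le d_i\le d/4$. Every $A\in M_d(K)$ is similar to a block matrix whose $i$-th diagonal block lies in $\cD_{d_i}$ for each $i$. If $A$ is traceless and not scalar, then these blocks can all be taken traceless.
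\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The case $n=1$ is trivial, so let $n\ge2$ and $m=n-2$. Choose a word with nonzero coefficient in $f$. If $f$ is not a sum of commutators, choose it in a cyclic class whose coefficients have nonzero sum. Call its first letter $x$, its last letter $y$, and the other letters $z_1,\ldots,z_m$. Then
\begin{equation}\label{eq:f}
f=\sum c_{\al,\be,\ga}\,\al x\be y\ga+\sum c'_{\al,\be,\ga}\,\al y\be x\ga .
\end{equation}
The sums run over the triples of (possibly empty) words in $z_1,\ldots,z_m$ such that $\al\be\ga$ contains each $z_i$ once. Put
\[
g=\sum c_{\emptyset,\be,\emptyset}\,\be,\qquad
\tilde g=g+\sum c'_{\al,\emptyset,\ga}\,\ga\al,\qquad
h=\sum c_{\al,\be,\emptyset}\,\al x\be .
\]
Thus $hy$ is the part of $f$ ending in $y$, and $xgy$ is the part that also begins with $x$. The coefficient of $\be$ in $\tilde g$ is the sum of the coefficients of $f$ over the cyclic class of $x\be y$. By our choice $g\ne0$, and $\tilde g\ne0$ if and only if $f$ is not a sum of commutators.

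\subsection{One-wiggle families and the general strategy}\label{subsec:wiggle}

As in \cite{DK16}, we fix all the variables but one. We substitute a tuple $T=(X,Z_1,\ldots,Z_m)$ for $(x,z_1,\ldots,z_m)$ and wiggle $y$. The resulting values $f(T,Y)$ form a linear space contained in $\Image f$.

Let $\cD_d^f=\cD_d\cap\fsl_d(K)$ if $f$ is a sum of commutators, and $\cD_d^f=\cD_d$ otherwise. Call $d$ \textbf{admissible} if there is $T\in M_d(K)^{n-1}$ such that
\begin{equation}\label{eq:adm}
h(T)\text{ is invertible}\qquad\text{and}\qquad f(T,M_d(K))\supseteq\cD_d^f .
\end{equation}
The first condition allows such tuples to be combined.

\begin{lemma}[Vitas, cf.~{\cite[Proposition 2.1]{Vit26b}}]\label{lem:glue}
Let $d=d_1+\cdots+d_r$ with all $d_i$ admissible. There is $T\in M_d(K)^{n-1}$ such that $h(T)$ is invertible and $f(T,M_d(K))$ contains every block matrix whose diagonal blocks lie in $\cD^f_{d_1},\ldots,\cD^f_{d_r}$. In particular, if $f$ is not a sum of commutators, then $d$ is admissible.
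\end{lemma}

\begin{proof}
Let $T_i$ satisfy \eqref{eq:adm} in size $d_i$, and put $T=\bigoplus_i\lambda_iT_i$. The map $Y\mapsto f(T,Y)$ acts on each block of $Y$ separately. On the block $(i,i)$ it is $\lambda_i^{n-1}f(T_i,\cdot)$. On the block $(i,j)$ with $i\ne j$, its determinant is a polynomial in $(\lambda_i,\lambda_j)$. This polynomial is nonzero, since at $(1,0)$ the map is left multiplication by $h(T_i)$. It remains to choose $\lambda_1,\ldots,\lambda_r\in K^\times$ at which all these determinants are nonzero.
\end{proof}

In view of Lemmas \ref{lem:blocks} and \ref{lem:glue}, we need enough admissible sizes of order $n$ to write every $d\ge Cn$ as a sum of them. Lemma \ref{lem:blocks} restricts the summands only mildly.

\subsection{$d$ a multiple of a large prime}\label{subsec:prime}

Fix a prime $p\ge2n$ with $p\ne\chr K$. Let $u,v\in M_p(\Kb)$ be the clock and the shift. As in \cite{Vit26b}, we substitute matrices of the form $u^qv$.

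\begin{lemma}\label{lem:data}
There are $q_1,\ldots,q_m\in\F_p$ such that the matrices $U_i=u^{q_i}v$ and $\Pi=U_1\cdots U_m$ satisfy
\[
g(U)=\kappa\Pi,\qquad\tilde g(U)=\tilde\kappa\Pi,
\]
where $\kappa\ne0$, and $\tilde\kappa\ne0$ unless $f$ is a sum of commutators.
\end{lemma}

\begin{proof}
Put $\zeta_i=\omega^{q_i}$. For a permutation $\sigma$, relation \eqref{eq:keyRel} gives
\[
U_{\sigma(1)}\cdots U_{\sigma(m)}=\Big(\prod_{j=1}^m\zeta_{\sigma(j)}^{\,j-1}\Big)u^{q_1+\cdots+q_m}v^m .
\]
Different permutations give different monomials in the $\zeta_i$. So $g(U)$ and $\tilde g(U)$ are multiples of $u^{q_1+\cdots+q_m}v^m$ by polynomials in the $\zeta_i$ of degree at most $m$ in each variable. The first polynomial is nonzero, and so is the second if $\tilde g\ne0$. The product of the nonzero ones has degree at most $2m<p$ in each variable. Hence it does not vanish on all $m$-tuples of $p$-th roots of unity.
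\end{proof}

Fix such $q_i$ and put
\[
\theta=1-\tilde\kappa/\kappa .
\]
Then $\theta=1$ if and only if $f$ is a sum of commutators.

Let $\T=(\Kb^\times)^m$, with coordinatewise multiplication, and let $[m]=\{1,\ldots,m\}$. For $\mu=(\mu(1),\ldots,\mu(m))\in\T$ and $S\subseteq[m]$, write $\mu^{\pm S}=\prod_{i\in S}\mu(i)^{\pm1}$. The value $\be(\mu)$ of a word $\be$ occurring in \eqref{eq:f} is one of the monomials $\mu^S$. For $k\in\F_p$ define polynomials $P_k,Q_k$ on $\T$ by
\begin{align}
P_k(\mu)\,u^k&=\sum c_{\al,\be,\ga}\,\be(\mu)\;\al(U)\be(U)\Pi^{-1}u^k\ga(U),\label{eq:P}\\
Q_k(\mu)\,u^k&=\sum c'_{\al,\be,\ga}\,\al(\mu)\ga(\mu)\;\al(U)\Pi^{-1}u^k\be(U)\ga(U).\label{eq:Q}
\end{align}
This makes sense because each summand is a scalar multiple of $u^k$, by \eqref{eq:keyRel}. Both $P_k$ and $Q_k$ are linear combinations of the monomials $\mu^S$.

\begin{lemma}\label{lem:PQ}
These polynomials have the following properties.
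\begin{enumerate}[label={\rm(\alph*)}]
\item\label{it:a} The coefficient of $\mu^{[m]}$ in $P_k$ is $\kappa$. In particular, $P_k\ne0$.
\item\label{it:b} The coefficient of $\mu^{[m]}$ in $Q_0$ is $-\theta\kappa$.
\item\label{it:c} For each $S\subseteq[m]$ there is a polynomial $\varphi_S$ of degree at most $m$ such that, for all $k$, the coefficient of $\mu^S$ in $Q_k$ is $\varphi_S(\omega^{-k})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The terms of \eqref{eq:P} containing $\mu^{[m]}$ have $\al=\ga=\emptyset$ and contribute $g(U)\Pi^{-1}u^k$. This gives \ref{it:a}. The corresponding terms of \eqref{eq:Q} have $\be=\emptyset$. In that case $\al(U)\Pi^{-1}\ga(U)$ is scalar, so it equals its conjugate $\ga(U)\al(U)\Pi^{-1}$. Hence the coefficient in \ref{it:b} is $\tilde\kappa-\kappa=-\theta\kappa$. Finally, \ref{it:c} follows from
\[
u^k\be(U)\ga(U)=\omega^{-k\deg(\be\ga)}\be(U)\ga(U)u^k .\qedhere
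\]
\end{proof}

We now introduce the twist. For $(a,b)\in\F_p^2$ let $W=u^av^b$, and define $\ep\in\T$ by $\ep(i)=\omega^{bq_i-a}$. By \eqref{eq:keyRel},
\begin{equation}\label{eq:twist}
WU_iW^{-1}=\ep(i)U_i,\qquad WuW^{-1}=\omega^bu .
\end{equation}
Fix $s\ge3$ and put $R_k=-Q_k/P_k$. On the irreducible variety
\[
\Sigma=\{(\mu_0,\ldots,\mu_{s-1})\in\T^s\mid\mu_0\mu_1\cdots\mu_{s-1}=1\}
\]
consider the rational functions
\begin{equation}\label{eq:F}
F_k=\omega^{-bk}R_k(\ep\mu_0)R_k(\mu_1)\cdots R_k(\mu_{s-1}).
\end{equation}
The determinant of our $k$-th linear system will be a multiple of $1-F_k$.

\begin{lemma}\label{lem:lines}
Let $J=\F_p$ if $\theta^s\ne1$, and $J=\F_p\setminus\{0\}$ if $\theta^s=1$. There is $(a,b)\in\F_p^2$ such that $F_k\not\equiv1$ for every $k\in J$.
\end{lemma}

\begin{proof}
For $k\in J$ let $\Omega_k$ be the set of pairs $(a,b)$ for which $F_k\equiv1$. We first show that $\Omega_k$ is empty or an affine line.

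Suppose $\Omega_k\ne\emptyset$, so that $R_k\ne0$. Take $\mu_1,\ldots,\mu_{s-1}$ as coordinates on $\Sigma$. In the identity $F_k\equiv1$, replace $(\mu_1,\mu_2)$ by $(\lambda\mu_1,\lambda^{-1}\mu_2)$ with $\lambda\in\T$. This leaves $\mu_0$ unchanged, so
\[
R_k(\lambda\mu_1)/R_k(\mu_1)=R_k(\mu_2)/R_k(\lambda^{-1}\mu_2).
\]
The two sides involve different variables and are therefore a nonzero constant. Hence the nonempty set of points of $\T$ at which $R_k$ is regular and nonzero is invariant under all translations, so it is $\T$. This means that $R_k$ is a unit in the ring of Laurent polynomials, that is, a nonzero multiple of a Laurent monomial. The monomial $\mu^{[m]}$ occurs in $P_k$, and all exponents in $Q_k=-R_kP_k$ are $0$ or $1$. Therefore
\begin{equation}\label{eq:mono}
R_k=\theta_k\,\mu^{-S_k}\qquad\text{for some }\theta_k\in\Kb^\times\text{ and }S_k\subseteq[m].
\end{equation}
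Write $q(S)=\sum_{i\in S}q_i$. Substituting \eqref{eq:mono} in \eqref{eq:F} gives, for all $(a,b)$,
\[
F_k=\theta_k^s\,\omega^{a|S_k|-b(k+q(S_k))} .
\]
The vector
\[
\nu_k=\big(|S_k|,\,-k-q(S_k)\big)\in\F_p^2
\]
is nonzero. Otherwise, since $m<p$, we would have $S_k=\emptyset$ and $k=0$. Then $R_0$ would be the constant $\theta$, by Lemma \ref{lem:PQ}\ref{it:a} and \ref{it:b}, and $\Omega_0\ne\emptyset$ would give $\theta^s=1$, contrary to $0\in J$. So $\Omega_k$ is an affine line with normal vector $\nu_k$.

Now suppose that the sets $\Omega_k$ cover $\F_p^2$. By counting points, $J=\F_p$ and the $\Omega_k$ are $p$ pairwise disjoint lines. Thus \eqref{eq:mono} holds for all $k$, and the vectors $\nu_k$ are proportional. Since $\nu_0\ne0$, we have $S_0\ne\emptyset$. So the first coordinate of $\nu_0$, and hence of every $\nu_k$, is nonzero. If $S_k=S_l$, proportionality now forces $k=l$. The sets $S_k$ are therefore pairwise distinct.

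Choose $k$ with $|S_k|$ minimal and put $S=[m]\setminus S_k$. By \eqref{eq:mono} and Lemma \ref{lem:PQ}\ref{it:a}, for each $l$ the monomial $\mu^{[m]\setminus S_l}$ occurs in $Q_l$ and is divisible by all the monomials of $Q_l$. In particular $\varphi_S\ne0$. As $p\ge m+2$, there is $l\ne k$ with $\varphi_S(\omega^{-l})\ne0$. Then $\mu^S$ occurs in $Q_l$, so $S_l\subseteq S_k$. By minimality $S_l=S_k$, a contradiction.
\end{proof}

\begin{prop}\label{prop:sp}
Let $s\ge3$. If $f$ is a sum of commutators, or if $\theta^s\ne1$, then $sp$ is admissible.
\end{prop}

\begin{proof}
We first work over $\Kb$. Identify $M_{sp}$ with $M_s\otimes M_p$, and index the matrix units $E_{ij}$ of $M_s$ by $\Z/s\Z$. Take $(a,b)$ from Lemma \ref{lem:lines}, and put $W_0=u^av^b$ and $W_j=I_p$ for $j\ne0$. For $t_0,\ldots,t_{s-1}\in\T$, define $T=(X,Z_1,\ldots,Z_m)$ by
\[
X=\sum_jE_{j,j+1}\otimes W_j,\qquad Z_i=\sum_jt_j(i)\,E_{jj}\otimes U_i .
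\]
We wiggle $y$ through the matrices
\[
Y_{j,k}=E_{j+1,j}\otimes\Pi^{-1}W_j^{-1}u^k\qquad(j\in\Z/s\Z,\ k\in\F_p).
\]
Put $\mu_j=t_{j+1}/t_j$. Every point of $\Sigma$ arises in this way. At $(T,Y_{j,k})$ the words $\al x\be y\ga$ and $\al y\be x\ga$ take the respective values
\begin{gather*}
t_j^{[m]}\be(\mu_j)\;E_{jj}\otimes\al(U)W_j\be(U)\Pi^{-1}W_j^{-1}u^k\ga(U),\\
t_j^{[m]}\al(\mu_j)\ga(\mu_j)\;E_{j+1,j+1}\otimes\al(U)\Pi^{-1}W_j^{-1}u^k\be(U)W_j\ga(U).
\end{gather*}
For $j=0$, relations \eqref{eq:twist} give
\begin{align*}
W_0\be(U)\Pi^{-1}W_0^{-1}&=\ep^{-[m]}\be(\ep)\,\be(U)\Pi^{-1},\\
W_0^{-1}u^k\be(U)W_0&=\ep^{-[m]}\omega^{-bk}\al(\ep)\ga(\ep)\,u^k\be(U).
\end{align*}
So, up to a nonzero scalar factor, $f(T,Y_{j,k})$ equals
\begin{equation}\label{eq:values}
\begin{cases}
\big(P_k(\ep\mu_0)E_{00}+\omega^{-bk}Q_k(\ep\mu_0)E_{11}\big)\otimes u^k,&j=0,\\[0.5ex]
\big(P_k(\mu_j)E_{jj}+Q_k(\mu_j)E_{j+1,j+1}\big)\otimes u^k,&j\ne0.
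\end{cases}
\end{equation}
For fixed $k$, the coefficients of these $s$ values with respect to the matrices $E_{jj}\otimes u^k$ form a cyclic bidiagonal matrix. Its determinant is
\[
P_k(\ep\mu_0)P_k(\mu_1)\cdots P_k(\mu_{s-1})\,(1-F_k).
\]
Similarly,
\[
h(T)=\sum_jt_j^{[m]}H_j(\mu_j)\,E_{j,j+1}\otimes W_j\Pi,
\]
where $H_j$ is a polynomial in which $\mu^{[m]}$ has coefficient $\kappa$.

Choose a point of $\Sigma$ at which all the values of $P_k$ and $H_j$ appearing above are nonzero, and $F_k\ne1$ for all $k\in J$. Then $h(T)$ is invertible. For $k\in J$ the $s$ values \eqref{eq:values} are linearly independent, and for every $k$ the first $s-1$ of them are. If $\theta^s\ne1$, the values $f(T,Y_{j,k})$ therefore span all diagonal matrices. If $f$ is a sum of commutators, they span a space of dimension at least $sp-1$, which must be the space of all traceless diagonal matrices.

It remains to descend to $K$. Put $b_0=b$ and $b_j=0$ for $j\ne0$. Let $\mathcal T$ be the linear space of tuples with
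\[
X\in\sum_jE_{j,j+1}\otimes\cD_pv^{b_j},\qquad Z_i\in\sum_jE_{jj}\otimes\cD_pv,
\]
and let $\mathcal Y=\sum_jE_{j+1,j}\otimes\cD_pv^{-m-b_j}$. Both spaces are defined by the vanishing of certain entries. Over $\Kb$ they contain the tuple and the matrices $Y_{j,k}$ used above. For every $T\in\mathcal T$, the block structure and the grading of $M_p$ show that $f(T,\cdot)$ maps $\mathcal Y$ into $\cD^f_{sp}$. The minors of this map and $\det h(T)$ are polynomials on $\mathcal T$ with coefficients in $K$. We have shown that $\det h(T)$ and some minor of size $\dim\cD^f_{sp}$ are nonzero polynomials. Since $K$ is infinite, both are nonzero at some $T\in\mathcal T$ with entries in $K$. This $T$ satisfies \eqref{eq:adm}.
\end{proof}

\begin{cor}\label{cor:78}
For every prime $p\ge2n$ with $p\ne\chr K$, both $7p$ and $8p$ are admissible.
\end{cor}

\begin{proof}
For sums of commutators this is part of Proposition \ref{prop:sp}. Otherwise $\theta\ne1$, and sums of admissible sizes are admissible by Lemma \ref{lem:glue}. If $\theta^7\ne1$, then $7p$ is admissible. If $\theta^7=1$, then $\theta^3\ne1\ne\theta^4$, and we use $7p=3p+4p$. Likewise, we use $8p=4p+4p$ if $\theta^4\ne1$, and $8p=3p+5p$ if $\theta^4=1$.
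\end{proof}

\subsection{$d\ge Cn$}\label{subsec:large}

We use the three primes theorem with almost equal summands. In the form proved by Matom\"aki, Maynard and Shao \cite{MMS17}, it says that for each $\vartheta>11/20$, every sufficiently large odd integer $N$ is a sum of three primes $p_i$ with $|p_i-N/3|\le N^\vartheta$. We only need the weaker conclusion $p_i=(1+o(1))N/3$.

\begin{lemma}\label{lem:primes}
There is an absolute constant $d_0$ with the following property. Every $d\ge d_0$ can be written as $d_1+\cdots+d_r$, where $r\ge6$ and $d_i\in\{7p_i,8p_i\}$ for primes $p_i\ne\chr K$ with $d/100\le p_i\le d/32$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer, and let $\rho\in\{3,4,5,6\}$ have the same parity as $N$. By the prime number theorem there is a prime $p=(1+o(1))N/\rho$. Apply the three primes theorem to the odd number $N-(\rho-3)p$. It shows that $N$ is a sum of $\rho$ primes, each of size $(1+o(1))N/\rho$. There are two choices of $\rho$, and for large $N$ the two representations have no prime in common. So one of them avoids $\chr K$.

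Choose $\de$ with $|\de|\le7$ and $8\de\equiv d\pmod{15}$. Then $d=7N+8(N+\de)$ for an integer $N=d/15+O(1)$. Decompose $N$ and $N+\de$ as above. All the primes obtained lie between $(1-o(1))d/90$ and $(1+o(1))d/45$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:thm1}]
Let $d\ge\max(200n,d_0)$, and decompose $d$ as in Lemma \ref{lem:primes}. Then $p_i\ge2n$, so each $d_i$ is admissible by Corollary \ref{cor:78}. Also $2\le d_i\le d/4$, so Lemma \ref{lem:blocks} applies.

If $f$ is not a sum of commutators, Lemmas \ref{lem:blocks} and \ref{lem:glue} give $\Image f=M_d(K)$. If $f$ is a sum of commutators, they show that $\Image f$ contains every nonscalar traceless matrix. These matrices span $\fsl_d(K)$, and $0\in\Image f\subseteq\fsl_d(K)$. Nonzero traceless scalars exist only when $\chr K$ divides $d$. In that case $K$ is algebraically closed by assumption, and they lie in $\Image f$ by Lemma \ref{lem:scalar}. Thus we may take $C=\max(200,d_0)$.
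\end{proof}

\begin{remark}
Some sizes need no analytic number theory. Every integer $M\ge42$ is a sum of at least six terms equal to $7$ or $8$. So the conclusion of Theorem \ref{thm:main}\ref{it:thm1} holds for $d=Mp$ whenever $M\ge42$ and $p\ge2n$ is a prime other than $\chr K$.
\end{remark}

\subsection{$d$ arbitrary}\label{subsec:all}

In this subsection $K$ is algebraically closed, topological terms refer to the Zariski topology, and we drop the earlier choice of $x$ and $y$. Recall that a morphism of smooth varieties is open on the open set where its differential is surjective.

\begin{lemma}\label{lem:open}
Let $V\subseteq\Image f$ be a linear space containing a nilpotent matrix $N$ of rank one such that $V+[M_d(K),N]=M_d(K)$. Then $\Image f$ contains all nonscalar matrices.
\end{lemma}

\begin{proof}
The morphism $\GL_d\times V\to M_d$ given by $(B,Y)\mapsto BYB^{-1}$ has surjective differential at $(I_d,N)$. So $\Image f$ contains a neighbourhood of $N$, and hence of the similar matrix $e_{21}$. A nonscalar matrix is similar to a matrix $A$ with $A_{21}=1$. Let $B_\de=\diag(\de,\de^{-1},1,\ldots,1)$. Then $\de^2B_\de AB_\de^{-1}$ is polynomial in $\de$ and equals $e_{21}$ at $\de=0$. It therefore lies in $\Image f$ for some $\de\ne0$, and so does $A$.
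\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\ref{it:thm2}]
The case $d=1$ is trivial, and Conjecture \ref{conj:kap} holds for $d=2$ over quadratically closed fields \cite{KMR12}. Let $d\ge3$. If the coefficients of $f$ have nonzero sum, then $f(I_d,\ldots,I_d,\cdot)$ is surjective. So assume that the sum is zero; then $f$ vanishes on commuting matrices.

By hypothesis $f$ is nonzero at some tuple with entries in $\{e_{11},e_{12},e_{22}\}$. Exactly one entry of this tuple is $e_{12}$, and we call the corresponding variable $y$. Write $f=\sum c_{\al,\be}\,\al y\be$, where $\al,\be$ are words in the other variables. The commutative polynomial $\pi(\lambda,\mu)=\sum c_{\al,\be}\,\al(\lambda)\be(\mu)$ is then nonzero. If $T_0$ is a tuple of diagonal matrices whose $i$-th diagonal entries form the vector $\lambda_i\in K^{n-1}$, then
\[
f(T_0,e_{ij})=\pi(\lambda_i,\lambda_j)e_{ij}.
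\]
So for generic $T_0$, the map $f(T_0,\cdot)$ vanishes on $\cD_d$ and is bijective on the space $\cH$ of matrices with zero diagonal. (This substitution is standard; cf.~\cite{Mes13} and \cite[Theorem 5.2]{FK22}.) By Proposition \ref{prop:fill}, $\Image f$ contains all nonscalar traceless matrices. By Lemma \ref{lem:scalar}, it contains all scalars in its span. If $\Tr f$ vanishes identically on $M_d(K)$, it follows that $\Image f=\fsl_d(K)$. Otherwise it suffices to verify the hypothesis of Lemma \ref{lem:open}, which we do by deforming $\cH$.

Consider the parameters $\xi=(T_0,T_1,\Psi)$, where $T_0$ is a diagonal tuple, $T_1\in M_d(K)^{n-1}$, and $\Psi\colon\cH\to\cD_d$ is linear. Put
\[
V_t=\{f(T_0+tT_1,\,H+\Psi H)\mid H\in\cH\}\subseteq\Image f .
\]
Write $Y^\circ\in\cH$ for the off-diagonal part of a matrix $Y$. For generic $T_0$, the endomorphism $H\mapsto f(T_0+tT_1,H+\Psi H)^\circ$ of $\cH$ is invertible at $t=0$, and hence for $t$ in a neighbourhood of $0$. For such $t$,
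\[
V_t=\{H+G_tH\mid H\in\cH\}
\]
with a linear map $G_t\colon\cH\to\cD_d$. This map is rational in $(t,\xi)$ and regular at $t=0$, and $G_0=0$.

Since $\Tr f$ does not vanish identically, some of the rational functions $\Tr G_te_{ij}$ $(i\ne j)$ of $(t,\xi)$ are nonzero. Conjugation by permutation matrices acts on $\xi$ and permutes these functions transitively. So they all have the same finite order $\rho$ in $t$. Fix a generic $\xi$. Then $t^{-\rho}\Tr G_t$ is regular at $t=0$, and its value there is a linear form $\ell$ on $\cH$ with $\ell(e_{ij})\ne0$ for all $i\ne j$.

Define a linear map $\Lambda_t\colon M_d(K)\to K^d$ by
\[
\Lambda_t(Y)=\big((Y-G_tY^\circ)_{11},\ldots,(Y-G_tY^\circ)_{d-1,d-1},\;t^{-\rho}\Tr G_tY^\circ\big).
\]
Then $\Lambda_0(Y)=(Y_{11},\ldots,Y_{d-1,d-1},\ell(Y^\circ))$, while for $t\ne0$
\begin{equation}\label{eq:kerL}
\ker\Lambda_t\cap\fsl_d(K)=V_t\cap\fsl_d(K).
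\end{equation}
As $d\ge3$, we can choose $w_2,\ldots,w_d\in K^\times$ with $\sum_jw_j\ell(e_{1j})=0$. The matrix $N_0=\sum_jw_je_{1j}$ is nilpotent of rank one, and $\Lambda_0(N_0)=0$. The diagonal part of $[e_{j1},N_0]$ is $w_j(e_{jj}-e_{11})$ for $j\ge2$, and $[e_{22},N_0]=-w_2e_{12}$. Hence $\Lambda_0([M_d(K),N_0])=K^d$.

It follows that the morphism $(t,B)\mapsto(t,\Lambda_t(BN_0B^{-1}))$ has surjective differential at $(0,I_d)$, which it sends to $(0,0)$. The image of the set where its differential is surjective is open, so it contains a point $(t,0)$ with $t\ne0$. For this $t$ there is a conjugate $N$ of $N_0$ with
\[
\Lambda_t(N)=0,\qquad\Lambda_t([M_d(K),N])=K^d .
\]
By \eqref{eq:kerL}, $N\in V_t$ and $\fsl_d(K)\subseteq V_t+[M_d(K),N]$. Moreover $V_t\not\subseteq\fsl_d(K)$, because the last component of $\Lambda_t$ is nonzero. So Lemma \ref{lem:open} applies to $V_t$, and $\Image f=M_d(K)$.
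\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:blocks}}\label{app:proof}

We replace the Jordan form by a tridiagonal form, obtained by the classical Lanczos procedure.

\begin{lemma}\label{lem:tri}
Every $A\in M_d(K)$ is similar to a tridiagonal matrix. If $A$ is not scalar, the $(2,1)$ entry of this matrix can be taken nonzero.
\end{lemma}

\begin{proof}
Consider first multiplication by $t$ on $V=K[t]/(\psi)$, where $\deg\psi=k$. A linear form $\phi$ on $V$ defines a symmetric bilinear form $\phi(ab)$. For $1\le l\le k$, the Gram determinant of $1,t,\ldots,t^{l-1}$ is a polynomial in $\phi$. It is nonzero, as one sees by taking $\phi(t^{l-1})=1$ and $\phi(t^j)=0$ for $j<l-1$. Choose $\phi$ making all these determinants nonzero. Orthogonalization gives an orthogonal basis $\psi_0,\ldots,\psi_{k-1}$, with $\psi_j$ monic of degree $j$ and $\phi(\psi_j^2)\ne0$. Since $\phi(t\psi_i\psi_j)=0$ for $|i-j|\ge2$, multiplication by $t$ is tridiagonal in this basis, and its subdiagonal entries are $1$.

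Now apply this to each block of the rational canonical form of $A$, starting with the largest. That block has size at least two if $A$ is not scalar.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:blocks}]
We colour the indices $1,\ldots,d$, using colour $i$ exactly $d_i$ times. First list $d_1-1$ copies of colour $1$, then $d_2-1$ copies of colour $2$, and so on. Assign this list to the indices $r+1,r+3,\ldots$ and then to $r+2,r+4,\ldots$. Consecutive indices receive terms of the list at distance at least $(d-r)/2-1\ge d/4-1$, whereas equal terms are at distance at most $d/4-2$. Next give $1,\ldots,r$ distinct colours, with $1$ coloured like $r+1$. Now any two consecutive indices have different colours.

By Lemma \ref{lem:tri} we may assume that $A$ is tridiagonal. Then
\begin{equation}\label{eq:col}
A_{ij}=0\quad\text{whenever $i\ne j$ have the same colour.}
\end{equation}
Sorting the basis by colour proves the first assertion.

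Let $A$ be traceless and not scalar, so that we may also assume $A_{21}\ne0$. For $i\le r$, let $-\de_i$ be the sum of the entries $A_{jj}$ over the indices $j>r$ coloured like $i$. Then $\de_1+\cdots+\de_r=A_{11}+\cdots+A_{rr}$. We apply Proposition \ref{prop:fill} twice. Since $r\ge5$, a similarity acting only on the coordinates $1,\ldots,r-1$ arranges that $A_{11}=\de_1$ and $A_{22}\ne A_{33}$. A similarity acting only on the coordinates $2,\ldots,r$ then arranges that $A_{ii}=\de_i$ for all $i\le r$.

The entries with both indices larger than $r$ have not changed. Among the entries with exactly one index larger than $r$, only $A_{i,r+1}$ and $A_{r+1,i}$ with $2\le i\le r$ can be nonzero. So \eqref{eq:col} still holds, and the diagonal entries of each colour now add up to zero.
\end{proof}

\end{document}
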